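\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\d{{\rm d}}
\def\e{{\rm e}}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\ve{\varepsilon}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cC{\mathcal C}
\def\cG{\mathcal G}

\begin{document}
\title{Burgers equation with Dirichlet white noise boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the viscous Burgers equation on the half-line whose Dirichlet datum approximates a white noise of arbitrary fixed strength, shifted by a constant counterterm. The problem is scaling critical. We find all its limits. Apart from two degenerate ones, they form a one-parameter family of Markov processes. The law of these processes depends neither on the strength nor on the distribution of the approximating noise, and they are independent of the limiting white noise. The main step is the existence and universality of the near-critical scaling limit of the disordered pinning model, with fixed bounded disorder and exponent $\alpha\in[1/2,1)$.
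\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We investigate the nonlinear stochastic boundary value problem
\begin{equation}\label{E11}
\left\{\begin{array}{ll}
\partial_tX+X\partial_xX=\frac12\partial_x^2X,&x>0,\ t>0,\\[3pt]
X(t,0)=\dfrac{\d W}{\d t}(t),&t>0,\\[6pt]
X(0,x)=X_0(x),&x>0,
\end{array}\right.
\end{equation}
in which $W$ is a real Wiener process with variance $\sigma^2>0$. We ask whether \eqref{E11} has Markovian solutions and how they depend on $W$.

Linear parabolic equations with such boundary data were introduced by Da Prato and Zabczyk \cite{DZ}. Their solutions are singular at the boundary (on the half-line they have size $\sigma/x$) and were studied in weighted spaces in \cite{AB,BGPR}. Goldys and Peszat \cite{GP} proved that they are Markov processes in weighted $L^p$-spaces. Their motivation was to reach nonlinear equations, and they treated Lipschitz nonlinearities. The convective terms of fluid mechanics lie beyond this theory. The scaling $X\mapsto kX(k^2t,kx)$ preserves both the equation and the law of the noise, so the nonlinearity does not become small near the boundary. The Navier--Stokes equations are critical in the same sense. For them, global solutions were obtained in \cite{ABL} for fractional boundary noise with Hurst index above $3/4$.

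We treat \eqref{E11} for every $\sigma$. We regularise the noise, add a constant to it, and identify all possible limits (Theorem \ref{TB}). For most choices of the constant the solutions diverge or have a deterministic limit. In a narrow window they converge to a one-parameter family of nontrivial Markov processes, which do not depend on $\sigma$ and are independent of $W$.

The Cole--Hopf transformation turns \eqref{E11} into a disordered pinning model with exponent $\alpha=1/2$. Continuum limits of pinning models are known when the disorder is sent to zero with the mesh: see \cite{CSZ1} for $\alpha>1/2$, \cite{CSZ2,WY} for $\alpha=1/2$, and \cite{Go} for heavy tails. At fixed disorder the critical point is shifted \cite{DGLT,GLT} and the transition is at least of second order \cite{GT}. A finer picture was conjectured by Derrida and Retaux \cite{DR}, and parts of it were proved for recursive toy models \cite{CD,HMP}. We know of no earlier construction of a near-critical scaling limit at fixed disorder. Theorem \ref{TP} constructs it and proves that it is universal.

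Several of our tools are borrowed. The fractional moment criterion comes from \cite{DGLT}. The use of tail exponents, stopping times and localization is modelled on the work of Junk and Lacoin on directed polymers \cite{JL,La}. The coagulation equation of Section \ref{SU} and its exponential solutions appear in \cite{DR}. We compare two laws by Lindeberg's method, as was done for the critical two-dimensional stochastic heat flow \cite{CSZ3,Ts}. That object is also independent of its driving noise \cite{CaD,GuT}.

\section{Formulation of the problem}
Let $(\omega_n)_{n\in\mathbb Z}$ be independent, identically distributed, bounded and centred, with variance $\sigma^2>0$. Then $W^\ve(t)=\ve^{-1/2}\int_0^t\omega_{\lceil r/\ve\rceil}\d r$ converges in law to $W$ as $\ve\to0$. Let $(h_\ve)$ be a bounded family of constants and $X_0$ a bounded measurable function. We denote by $X^\ve$ the solution of \eqref{E11} with the boundary value
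$$
X^\ve(t,0)=g^\ve(t):=\frac{\d W^\ve}{\d t}(t)+\ve^{-1/2}h_\ve .
$$
That is, $X^\ve=-\partial_x\log\phi^\ve$, where
\begin{equation}\label{E21}
\partial_t\phi^\ve=\tfrac12\partial_x^2\phi^\ve,\qquad \partial_x\phi^\ve(t,0)=-g^\ve(t)\phi^\ve(t,0),\qquad \phi^\ve(0,x)=\phi_0(x):=\e^{-\int_0^xX_0}.
\end{equation}
We will use only the following structure of \eqref{E21}.

\begin{hypothesis}\label{H}
Let $\gamma\in(1/2,2/3]$, and let $h$ range over a compact interval. For integers $a\le b$, the weight $Z_{a,b}$ is a positive continuous function of $(h,\omega_a,\dots,\omega_b)$. This function depends only on $b-a$ and is nondecreasing in $h$. Moreover:
\begin{itemize}
\item[(i)] For $a\le m<b$,
\begin{equation}\label{cut}
Z_{a,b}=\sum_{a\le i\le m<j\le b}\vartheta\,Z_{a,i}(j-i)^{-1/\gamma}Z_{j,b}.
\end{equation}
The factors $\vartheta$ may depend on all the variables. They lie in $[C^{-1},C]$ and converge uniformly to $1$ as $j-i\to\infty$.
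\item[(ii)] For $a<m<b$, raising $\omega_m$ by $t$ raises $Z_{a,b}$ by at least $ctZ_{a,m-1}Z_{m+1,b}$.
\item[(iii)] The free energy $F(h)=\lim_NN^{-1}\E\log Z_{1,N}$ vanishes near the left end of the interval and is positive near its right end.
\end{itemize}
\end{hypothesis}

We will see that $F$ is well defined, continuous and nondecreasing. Put $h_c=\max\{h\colon F(h)=0\}$.

\begin{example}
Let $K(n)>0$ and $K(n)\sim c_Kn^{-1-\alpha}$ with $\alpha\in[1/2,1)$. The disordered pinning model
$$
Z_{a,b}=c_K\sum_{r\ge1}\ \sum_{a=n_1<\dots<n_r=b}\ \prod_{i\le r}\e^{h+\omega_{n_i}}\prod_{i<r}K(n_{i+1}-n_i)
$$
satisfies Hypothesis \ref{H} with $\gamma=1/(1+\alpha)$.
\end{example}

\begin{lemma}\label{LA}
Problem \eqref{E21} defines weights which satisfy Hypothesis \ref{H} with $\gamma=2/3$. Their free energy is $F(h)=\lim_tt^{-1}\E\log\int_0^t\phi(r,0)\d r$, where $\phi$ solves \eqref{E21} with $\ve=1$, $h_\ve=h$ and $X_0=0$.
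\end{lemma}
The proof is in Appendix \ref{App}. The continuum version of \eqref{cut} is the following.

\begin{definition}
A \emph{pinning law} is the law of a locally finite random measure $Z$ on $\{(u,v)\in\mathbb R^2\colon u\le v\}$ with three properties. It is invariant under diagonal translations. The restrictions $Z_I$ of $Z$ to $I\times I$ are independent for disjoint intervals $I$. If $I'$ is adjacent to $I$ on the right, then almost surely
\begin{equation}\label{glue}
Z_{I\cup I'}(\d u,\d v)=Z_I(\d u,\d v)+Z_{I'}(\d u,\d v)+\int_{v',u'}Z_I(\d u,\d v')(u'-v')^{-1/\gamma}Z_{I'}(\d u',\d v).
\end{equation}
\end{definition}

We use the vague topology on measures, and we put
$$
Z^\ve=\ve^{1/\gamma}\sum_{a\le b}Z_{a,b}(h_\ve)\,\delta_{(\ve a,\ve b)} .
$$

\begin{theorem}\label{TP}
For every $\gamma\in(1/2,2/3]$ there are pinning laws $\mathbf P_\lambda$, $0<\lambda<\infty$, such that the following holds for every model satisfying Hypothesis \ref{H}. Suppose that $F(h_\ve)/\ve\to\lambda\in[0,\infty]$ as $\ve\to0$ along some sequence.
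\begin{itemize}
\item[(i)] If $0<\lambda<\infty$, then $(Z^\ve,W^\ve)$ converges in law to $(Z,W)$, where $Z$ has law $\mathbf P_\lambda$ and is independent of $W$.
\item[(ii)] For every bounded interval $I$ of positive length, $Z^\ve(I^2)$ tends in probability to $0$ if $\lambda=0$, and to $\infty$ if $\lambda=\infty$.
\end{itemize}
The laws $\mathbf P_\lambda$ are dilations of one another. Under $\mathbf P_\lambda$ we have $T^{-1}\E\log(1+Z([0,T]^2))\to\lambda$ as $T\to\infty$. Under $\mathbf P_1$,
\begin{equation}\label{UV}
\E\big(1-\e^{-Z([0,\delta]^2)}\big)\sim2\e^2\,\Gamma(1-\gamma)\,\frac{\delta}{(\log\delta)^2},\qquad\delta\to0 .
\end{equation}
\end{theorem}

Let $p^D_t$ be the Dirichlet heat kernel of $\frac12\partial_x^2$ on $(0,\infty)$, and let $q_t(x)=x(2\pi t^3)^{-1/2}\e^{-x^2/2t}$. Given a measure $Z$, define
\begin{equation}\label{E24}
\begin{aligned}
p_{r,t}(y,x)&=p^D_{t-r}(y,x)+2\sqrt{2\pi}\int_{r<u\le v<t}q_{u-r}(y)\,Z(\d u,\d v)\,q_{t-v}(x),\\
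\phi(t,x)&=\int_0^\infty\phi_0(y)p_{0,t}(y,x)\d y,\qquad X^Z=-\partial_x\log\phi .
\end{aligned}
\end{equation}

\begin{theorem}\label{TB}
Let $F$ be as in Lemma \ref{LA}, and suppose that $F(h_\ve)/\ve\to\lambda\in[0,\infty]$.
\begin{itemize}
\item[(i)] If $0<\lambda<\infty$, then $(X^\ve,W^\ve)$ converges in law to $(X^Z,W)$, where $Z$ has law $\mathbf P_\lambda$ with $\gamma=2/3$ and is independent of $W$. The convergence of $X^\ve$ is locally uniform on $(0,\infty)^2$. The field $X^Z$ solves the Burgers equation there, is not deterministic, and is a time-homogeneous Markov process.
\item[(ii)] If $\lambda=0$, then $X^\ve$ converges locally uniformly, in probability, to the deterministic function obtained by putting $Z=0$ in \eqref{E24}.
\item[(iii)] If $\lambda=\infty$, then $X^\ve(t,x)\to+\infty$ in probability for all $t,x>0$.
\end{itemize}
\end{theorem}

\begin{remark}
Every $\lambda\in(0,\infty)$ is attained by some $h_\ve\to h_c$, because $F$ is continuous. Every sequence has a subsequence along which $F(h_\ve)/\ve$ converges in $[0,\infty]$, so the list of limits is complete. In particular, no choice of the counterterm produces a limit which is a nonconstant function of $W$.
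\end{remark}

\begin{remark}
We do not determine the rate at which $h_\ve$ tends to $h_c$. The prediction of \cite{DR} corresponds to the order $(\log\ve)^{-2}$. Unbounded $\omega_n$ and exponents $\alpha\ge1$ are not covered.
\end{remark}

Here is the plan. Section \ref{SP} collects elementary inequalities. In Section \ref{ST} we prove that the near-critical partition functions have tails with exponent close to $\gamma$ and a prefactor of known order. This gives limit points in Section \ref{SL}. Section \ref{SC} derives an approximate linear equation for the difference of two such laws as a function of the scale. In Section \ref{SU} we show that this equation has only one growing solution, which can be removed by a dilation, and we deduce Theorem \ref{TP}. Theorem \ref{TB} is proved in Section \ref{SB}.

\section{Partition functions}\label{SP}
From now on Hypothesis \ref{H} holds and $\beta=1/(2\gamma)<1$. The constants $C,c>0$ may change from line to line. They do not depend on $h$ or on the scales involved. For an interval $I=(u,v]$ with integer ends put
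$$
Y_I=|I|^{-1/\gamma}\sum_{u<a\le b\le v}Z_{a,b},\qquad V_I=\sum_{u<a\le b\le v}(a-u)^{-\beta}Z_{a,b}(v+1-b)^{-\beta}\ge Y_I .
$$
We write $Y_N,V_N$ when $I=(0,N]$, and $S_N=1+\sum_{n\le N}Z_{1,n}$. By \eqref{cut}, for $a\le m<b$,
\begin{equation}\label{E31}
c_0Z_{a,m}Z_{m+1,b}\le Z_{a,b}\le CZ_{m+1,b}\sum_{i=a}^mZ_{a,i},\qquad Z_{a,b}\le C\sum_{i=a}^{b-1}(b-i)^{-1/\gamma}Z_{a,i}.
\end{equation}
For the second inequality, replace $j-i$ by $j-m$ in \eqref{cut}, and then apply \eqref{cut} to $Z_{m+1,b}$ with the cut at $m+1$. The first inequality shows that $F$ exists. Since $Z_{1,N}\ge cN^{-2/\gamma}Z_{a,b}$ for $1\le a\le b\le N$, we have $F\ge0$, and $Z_{1,N}$ may be replaced by $1+Y_N$ or $1+CV_N$ in the definition of $F$.

We have $(x+y)^{-1/\gamma}\le x^{-\beta}y^{-\beta}$. Hence for adjacent intervals
\begin{equation}\label{E32}
V_{I\cup I'}\le V_I+V_{I'}+CV_IV_{I'} .
\end{equation}
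More generally, let $J$ consist of $L\ge2$ consecutive blocks $I_1,\dots,I_L$ of equal length, and write $V_j=V_{I_j}$ and $\ell=\log L$. Repeated use of \eqref{cut} expands $V_J$ as a sum over sets of visited blocks $j_1<\dots<j_r$. The term of such a set is at most
\begin{equation}\label{chain}
j_1^{-\beta}(L+1-j_r)^{-\beta}\prod_{a\le r}CV_{j_a}\prod_{a<r}(j_{a+1}-j_a)^{-1/\gamma}.
\end{equation}
If $\gamma/2\le z\le\gamma$ and $L^{1-z/\gamma}\le C$, then
\begin{equation}\label{sums}
\sum_{j<i}j^{-\beta z}(i-j)^{-z/\gamma}\le C\ell\, i^{-\beta z},\qquad\sum_{i\le L}\pi_i\le C,\quad\text{where }\pi_i=\big(i(L+1-i)\big)^{-\beta z}.
\end{equation}
The function $t^z$ is subadditive. Hence, under the same conditions,
\begin{equation}\label{E35}
\E V_J^z\le Cm\qquad\text{if $\E V_j^z\le m$ for all $j$ and $\ell m$ is below a small constant.}
\end{equation}

\begin{lemma}\label{L31}
If $0<z\le1$ and $\Phi$ is concave and nondecreasing with $0\le\Phi(t)\le t^z$, then $\E\Phi(V_N)\le C\E\Phi(Y_N)+C(\E Y_N^z)^2$.
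\end{lemma}
\begin{proof}
Since $\beta<1$, the average of $V_{(u,u+n]}$ over $0\le u\le N/4$ and $N/4\le n\le3N/4$ is at most $CY_N$. By Jensen's inequality and stationarity, the average over $n$ of $\E\Phi(V_n)$ is at most $C\E\Phi(Y_N)$. The same holds with $t^z$ in place of $\Phi$. By Markov's inequality there is an $n$ for which both bounds hold, with a larger $C$, for $n$ and for $N-n$. Now apply \eqref{E32}.
\end{proof}

\begin{lemma}\label{L32}
For $1\le n\le N$,
$$
\E\log(1+Y_N)-C\le NF\le\min\Big\{\E\log(1+CV_N),\ \E\log\big(1+C(N/n)^{1/\gamma}Y_{N+2n}\big)\Big\}.
$$
In particular $F$ is continuous.
\end{lemma}
\begin{proof}
Cut $(0,LN]$ into $L$ blocks, and keep only the term which visits exactly the blocks with $Y_{I_j}>1$. A jump over $k$ blocks costs a factor at least $\e^{-Ck}$. So, if there is such a block,
\begin{equation}\label{E36}
\log Y_{LN}\ge\sum_{j\le L}\log^+Y_{I_j}-CL .
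\end{equation}
This gives the lower bound. By \eqref{E32}, $1+CV_I$ is submultiplicative, which gives the first upper bound. Apply that bound to $(u,v]$, average over $-n<u\le0$ and $N\le v<N+n$, and use Jensen's inequality. This gives the second one. With $n=1$ the bounds show that $F$ is a uniform limit of continuous functions.
\end{proof}

\section{Tail estimates}\label{ST}
\subsection{Localization}
Stop $S_n$ when it first reaches $B$, and use \eqref{E31}. The overshoot is at most a constant factor, so for $N\le\infty$ and $B,B'\ge1$,
\begin{equation}\label{sub}
\P(S_N\ge CBB')\le\P(S_N\ge B)\,\P(S_N\ge B').
\end{equation}
Let $U_t$ denote either $Z_{1,t}$ or $\sum_{a=1}^tZ_{a,t}$, and let $T_B=\min\{t\ge1\colon U_t\ge B\}$. By \eqref{E31},
$$
U_{t+n}\ge c_0U_tZ_{t+1,t+n},\qquad U_{t+1}\le C\big(1+\max_{i\le t}U_i\big).
$$

\begin{lemma}\label{L41}
Suppose that $\E(c_0Z_{1,n})^z>1$ at $h=h_c$ for some $n$. Then for $h\ge h_c$ and $B\ge1$, with constants depending on $z$,
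$$
\sum_{t\le N}\E[U_t^z;\,t<T_B]\le CB^z\big(\P(T_B\le2N)+\e^{-cN}\big).
$$
\end{lemma}
\begin{proof}
Replacing $n$ by a multiple, we may assume that the moment is at least $2$. Put $a_t=\E[U_t^z;\,t<T_B]$. Then
$$
2a_t\le\E[U_{t+n}^z;\,t<T_B]\le a_{t+n}+CB^z\P(t<T_B\le t+n).
$$
Iterate $\lfloor N/n\rfloor$ times, use $a_t\le B^z$, and sum over $t\le N$.
\end{proof}

\subsection{The critical point}
In this subsection $h=h_c$ and $U_t=Z_{1,t}$. Put
$$
\theta=\sup\{z\ge0\colon\E(c_0Z_{1,n})^z\le1\text{ for all }n\}.
$$
By supermultiplicativity, $z\le\theta$ whenever $\E Z_{1,n}^z$ grows subexponentially.

\begin{proposition}\label{P42}
At $h=h_c$ we have $\theta=\gamma$, and $cB^{-\gamma}\le\P(S_\infty\ge B)\le CB^{-\gamma}$ for $B\ge1$.
\end{proposition}
\begin{proof}
\emph{Step 1: $\theta\ge\gamma$.} By Lemma \ref{L32}, the medians of $Y_N$ are bounded. Let $\pi=\P(Y_N\ge t)>0$ and $L=\lceil1/\pi\rceil$. Then $Y_{LN}\ge tL^{-1/\gamma}$ with probability above $1/2$. Hence $\pi\le Ct^{-\gamma}$, and $\E Z_{1,N}^z\le C_zN$ for $z<\gamma$.

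\emph{Step 2.} We claim that for $\gamma<y\le1$,
\begin{equation}\label{E42}
\sum_{n\le N}\E Z_{1,n}^y\ge c_yN^{y/\gamma-1}.
\end{equation}
Put $a_n=\E Z_{1,n}^y$. By \eqref{cut}, for $n>m$,
$$
a_n\le C_y\max_{n'<n}a_{n'}\sum_{i\le m}a_i(m+1-i)^{1-y/\gamma}.
$$
Suppose that the last sum is less than $1/C_y$ for some $m$. Then the same is true for some $h>h_c$. For this $h$ the sequence $(a_n)$ is bounded, so $F(h)=0$, which is false. Thus the sum is at least $1/C_y$ for all $m$. Summing over $m\le N$ gives \eqref{E42}.

\emph{Step 3: $\theta<2$.} Put $u_n=\E Z_{1,n}$ and $v_n=\E Z_{1,n}^2$. By \eqref{E42}, $\sum_{n\le N}u_n\ge c\sqrt N$, so $\sum_nu_n^2=\infty$. Decompose $Z_{1,n}$ into martingale differences with respect to $\omega_1,\omega_2,\dots$. Hypothesis \ref{H}(ii) gives
$$
v_n\ge c\sum_{1<m<n}v_{m-1}u_{n-m}^2 .
$$
So there is a $k$ such that $v_n\ge2\min_{n-k\le m<n}v_m$ for $n>k$. Hence $v_n\to\infty$ and $\theta<2$.

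\emph{Step 4: $\theta=\gamma$.} By \eqref{E31} and the strong Markov property,
$$
\P\big(\max_{n\le M}c_0Z_{1,n}\ge B\big)^j\le\P\big(\max_{n\le jM}c_0Z_{1,n}\ge B^j\big)\le jMB^{-j\theta}.
$$
Letting $j\to\infty$ and then $M\to\infty$, we get $\P(T_B<\infty)\le CB^{-\theta}$. Let $y<\theta<z$. Split $Z_{1,t}^y$ according to the events $\{t<T_1\}$ and $\{T_{B/2}\le t<T_B\}$, $B=2,4,\dots$. H\"older's inequality and Lemma \ref{L41} give
$$
\sum_{t\le N}\E Z_{1,t}^y\le C\sum_{B=1,2,4,\dots}(NB^{-\theta})^{1-y/z}(B^{z-\theta})^{y/z}\le CN^{1-y/z}.
$$
Comparing with \eqref{E42}, we obtain $y/\gamma-1\le1-y/\theta$ whenever $\gamma<y\le1$ and $y<\theta$. If $\gamma<\theta\le1$, this fails for $y$ close to $\theta$. If $\theta>1$, the choice $y=1$ gives $\theta\ge2$, against Step 3.

\emph{Step 5.} Since $\theta<1$, Lemma \ref{L41} applies with $z=1$. By Markov's inequality, for both choices of $U$ and all $h\ge h_c$,
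\begin{equation}\label{loc}
\P\Big(\sum_{t\le N}U_t\ge B\Big)\le C\P(T_B\le2N)+C\e^{-cN}.
\end{equation}
This gives the upper bound for $S_\infty$. If the lower bound failed for some $B$, with a small enough $c$, then by \eqref{sub} $S_\infty$ would have a finite moment of order greater than $\gamma$. This contradicts $\theta=\gamma$.
\end{proof}

\subsection{Near the critical point}
Let $\mu_N$ be the smallest median of $Y_N$. Then $N^{1/\gamma}\mu_N$ is nondecreasing, and it exceeds $1$ for large $N$.

\begin{lemma}\label{L43}
Let $h\ge h_c$, $B\ge1$ and $0<z\le1$, and let $N$ be large. Let $\Phi$ be concave and nondecreasing with $\Phi(0)=0$. Then
\begin{gather}
\E\Phi(Y_N)\le C\E\Phi(\mu_NS_N),\label{E44}\\
\P(Y_{3N}\ge c\mu_NB)\ge c\P(S_N\ge B),\label{E45}\\
\P(S_N\ge B)\le CB^{-z}\,\E S_{3N}^z/\E S_N^z+C\e^{-cN},\label{E46}\\
\mu_{N'}\ge c\mu_NB(N/N')^{1/\gamma}\quad\text{if }N'\ge CN/\P(S_N\ge B).\label{E47}
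\end{gather}
\end{lemma}
\begin{proof}
Let $T$ be the first $t$ with $t^{1/\gamma}Y_t>N^{1/\gamma}\mu_N$. Then $\P(T\le N)\le1/2$, and $Y_N\le\mu_N$ if $T>N$. If $T\le N$, then \eqref{E31} gives $Y_N\le C\mu_NS_N'+Y_N'$, where the primes refer to the environment after $T$. Since $\Phi$ is subadditive, $\E\Phi(Y_N)\le C\E\Phi(\mu_NS_N)+\frac12\E\Phi(Y_N)$. This is \eqref{E44}.

By \eqref{loc}, with probability at least $c$ the process $U_t=\sum_aZ_{a,t}$ reaches $N^{1/\gamma}\mu_N$ by time $2N$. On this event $Y_{3N}\ge c\mu_NS'_N$, which proves \eqref{E45}. In the same way, with $U_t=Z_{1,t}$, we get $\E S_{3N}^z\ge cB^z\P(T_B\le2N)\E S_N^z$. Together with \eqref{loc} this gives \eqref{E46}. For \eqref{E47}, apply \eqref{E45} in $\lfloor N'/3N\rfloor$ disjoint blocks.
\end{proof}

\begin{proposition}\label{P44}
There are constants $s_1,K_0$ such that the following holds for $s\ge s_1$. Let $h\downarrow h_c$ and $N\to\infty$ with $\limsup NF(h)\le\e^{-s}$. Then $\limsup\E V_N^{\gamma/2}\le C$, and
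$$
\limsup\P(V_N\ge t)\le Cs^{-2}t^{-\gamma(1-K_0/2s)},\qquad t>0.
$$
If $NF(h)\to\e^{-s}$, then also $\liminf\P(Y_N\ge t)\ge cs^{-2}t^{-\gamma}$ for $t\ge1$.
\end{proposition}
\begin{proof}
Let $0<p\le p_0$, where $p_0$ is a small constant. Put $z=\gamma(1-p)$, $A_N=\E S_N^z$ and $m_N=\E Y_N^z$. Throughout, $h>h_c$ is close to $h_c$, depending on $p$. The constants do not depend on $p$.

\emph{Step 1: two scales.} Fix a large constant $C_1$. By iterating \eqref{sub} we find $K\ge2$ with the following property. If $\P(S_N\ge B)\le C_1B^{-\gamma}$ for $1\le B\le\e^{K/p}$, then $\P(S_N\ge B)\le CB^{-\gamma(1-p/2)}$ for all $B\ge1$, and so $A_N\le C_2/p$. Let $N_p'$ be the first $N$ for which the premise fails. Let $N_p$ be the first $N$ with $A_N\ge2C_2/p$. Since $F(h)>0$, we have $N'_p\le N_p<\infty$. By \eqref{E31}, $A_{N_p}\le C/p$. By Proposition \ref{P42} and continuity in $h$, $N_p'\to\infty$ as $h\downarrow h_c$.

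By Proposition \ref{P42} and monotonicity in $h$, there is $N_0=N_0(p)$ such that
\begin{equation}\label{E48}
\P(S_N\ge B)\ge cB^{-\gamma}\quad\text{for }N\ge N_0,\ 1\le B\le\e^{2K/p}.
\end{equation}
For such $N$ we get $A_N\ge c/p$ and, from \eqref{E47}, $\mu_{N'}\ge c\mu_N$ for $N\le N'\le N\e^{K/p}$. We may assume that $N'_p\ge N_0$. Now take the $B$ for which the premise fails at $N'_p$. If $C_1$ is large, \eqref{E47} gives an integer $L_0\le\e^{K/p}$ such that $\mu_{L_0N}\ge2\mu_N$ for all $N\ge N_p'$. Therefore
\begin{equation}\label{E49}
\mu_{N'}\ge c(N'/N)^{cp}\mu_N,\qquad N'\ge N\ge N_p' .
\end{equation}

\emph{Step 2: $\mu_{N_p}^\gamma\ge cp^2$.} For $N/4\le n\le N/2$, \eqref{cut} gives $S_N\le S_n+CS_n^*V_{(n,N]}$, where $S_n^*=N^\beta\sum_{i\le n}Z_{1,i}(n+1-i)^{-\beta}$. The average of $S_n^*$ over $n$ is at most $CS_{\lceil N/2\rceil}$. So $\E(S_n^*)^z\le CA_{\lceil N/2\rceil}$ for some $n$. By independence and Lemma \ref{L31},
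$$
A_N\le A_{\lceil N/2\rceil}\big(1+Cm_N+Cm_N^2\big).
$$
Apply this to those $N=\lceil2^{-j}N_p\rceil$, $j\ge0$, which are at least $N_p'$. Across these scales $A_N$ at least doubles, so the sum of the corresponding $m_N$ is at least $c$. By \eqref{E44}, $m_N\le C\mu_N^z/p$. By \eqref{E49}, the sum is therefore at most $C\mu_{N_p}^z/p^2$. The claim follows, because $p^{2/z}\ge cp^{2/\gamma}$.

\emph{Step 3: $\mu_N^\gamma\le Cp^2$ if $N_0\le N\le N_p\e^{-1/p}$.} By \eqref{cut}, $S_{2M}\ge S_M(1+cY_{(M,2M]})$. Hence
$$
A_{2M}\ge A_M\big(1+c\E[Y_M^z;\,Y_M\ge1]\big).
$$
There are at least $c/p$ scales $M=3\cdot2^jN$ with $2M\le N\e^{1/p}$. Across them $A_M$ changes by a bounded factor, so the last expectations have a bounded sum. Put $\bar\mu=\min(1,\mu_N)$. We may assume that $\bar\mu^\gamma\ge p^2$. By \eqref{E45} and \eqref{E48}, $\P(Y_M\ge t)\ge c\bar\mu^\gamma t^{-\gamma}$ for $1\le t\le\e^{1/p}$. So each expectation is at least $c\bar\mu^\gamma/p$, and $\bar\mu^\gamma\le Cp^2$. For small $p_0$ this proves the claim.

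\emph{Step 4.} Suppose that $N=\lfloor N_{2p}\e^{-1/2p}\rfloor\ge N_p$. Step 3, applied with $2p$, gives $\mu_N^\gamma\le Cp^2$. Step 2 and \eqref{E49} then give $(N/N_p)^{cp}\le C$. So in all cases $N_{2p}\le\e^{C/p}N_p$. Also, by Step 2 and \eqref{E49}, $\mu_N$ exceeds any given constant for $N=CN_{p_0}$ with $C$ large. Lemma \ref{L32} then gives $N_{p_0}F\ge c$. Summing a geometric series, we obtain for $p=2^{-j}p_0$
$$
N_pF\ge\e^{-C_3/p}.
$$

\emph{Step 5.} Given a large $s$, choose such a $p$ between $(C_3+2)/s$ and $2(C_3+2)/s$. Eventually $N_0\le N$ and $3N\e^{1/p}\le N_p$. Step 3 gives $\mu_N^z\le Cs^{-2}$, and \eqref{E46} gives $\P(S_N\ge B)\le CB^{-z}+o(1)$. By \eqref{E44},
$$
m_N\le C/s,\qquad\E\min(1,Y_N/t)\le Cs^{-2}t^{-z}+o(1).
$$
Lemma \ref{L31} transfers both bounds to $V_N$. This proves the upper bounds with $K_0=4(C_3+2)$. For $t<1$ the change of exponent costs only a constant, since the bound is trivial for $t^\gamma<s^{-2}$.

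Now suppose that $NF\to\e^{-s}$, and let $M=\lfloor N/3\rfloor$. If $s\,\E V_M^z$ were below a small constant, \eqref{E35} with $L=\lceil\e^{2s}\rceil$ and Lemma \ref{L32} would give $LMF\le C$. This is false for large $s$. By Lemma \ref{L31} and \eqref{E44}, $\mu_M^\gamma\ge cs^{-2}$. It remains to apply \eqref{E45}, Proposition \ref{P42} and monotonicity in $h$.
\end{proof}

\section{Limit laws}\label{SL}
For a pinning law and $I=(a,b)$ put $Y_I=|I|^{-1/\gamma}Z(I^2)$ and $V_I=\int(u-a)^{-\beta}(b-v)^{-\beta}Z_I(\d u,\d v)$. An interval of length $\e^{-s}$ is said to have \emph{scale} $s$. The corresponding variables are denoted by $Y_{[s]}$ and $V_{[s]}$. The bounds \eqref{chain}, \eqref{E35} and \eqref{E36} remain valid.

\begin{proposition}\label{P51}
If $F(h_\ve)/\ve\to\lambda\in(0,\infty)$, then $(Z^\ve)$ is tight. Every limit point is a pinning law under which $T^{-1}\E\log(1+Z([0,T]^2))\to\lambda$. For $s\ge s_1$ it satisfies
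\begin{align}
\P(V_{[s]}\ge t)&\le Cs^{-2}t^{-\gamma(1-K_0/2s)},&&t>0,\quad\text{if }\lambda\le1,\label{up}\\
\P(Y_{[s]}\ge t)&\ge cs^{-2}t^{-\gamma},&&t\ge1,\quad\text{if }\lambda=1.\label{low}
\end{align}
\end{proposition}
\begin{proof}
Tightness follows from Lemma \ref{L32}. Stationarity and independence pass to the limit. By stationarity, a given horizontal or vertical line almost surely has no mass.

Let $\beta<\beta'<1$. Averaging over $u$, as in Lemma \ref{L31}, shows that
\begin{equation}\label{wt}
\ve^{1/\gamma}\sum_{u<a\le b\le u+T/\ve}(\ve(a-u))^{-\beta'}Z_{a,b}\qquad\text{is tight for each }T.
\end{equation}
The same holds with the weight at the right end. So in \eqref{cut} the jumps with $\ve(j-i)\le\kappa$ contribute at most $\kappa^{2\beta'-2\beta}$ times a tight variable. On the other jumps the kernel is bounded and continuous, and $\vartheta\to1$. This proves \eqref{glue}.

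The bounds \eqref{up} and \eqref{low} follow from Proposition \ref{P44}. That proposition and \eqref{E32} also show that $Z^\ve([0,T]^2)$ has bounded moments of order $\gamma/2$. So we may pass to the limit in Lemma \ref{L32}, with $N\sim T/\ve$ and $n\sim1/\ve$. This gives the growth rate.
\end{proof}

We call such a limit point a \emph{limit law with parameter $\lambda$}. If $Z$ has a limit law $P$, let $P^{(a)}$ be the law of $\e^{a/\gamma}Z(\e^{-a}\,\cdot)$. Replacing $\ve$ by $\e^a\ve$ shows that it is a limit law with parameter $\e^{-a}\lambda$. Its variables $Y_{[s]},V_{[s]}$ have the same law as $Y_{[s+a]},V_{[s+a]}$ under $P$.

\section{Comparison of two laws}\label{SC}
We call a pinning law \emph{tame} if it satisfies \eqref{up}. The zero measure is tame. Put $z_s=\gamma(1-K_0/s)$. We increase $s_1$ when necessary, so that in particular $z_s\ge1/2$. With $z=z_s$, \eqref{up} implies
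\begin{equation}\label{E61}
\E V_{[s]}^z\le C/s,\qquad\P(V_{[s]}\ge t)\le Cs^{-2}t^{-z},\quad t>0 .
\end{equation}
We use freely that $t^z$ and $t^\gamma$ are comparable when $|\log t|\le Cs$.

\subsection{Exchange of blocks}
Let $I=(a,b)$ have scale $s$. For a function $w(u,v)$, $a<u\le v<b$, put
$$
\|w\|=\sup|w(u,v)|(u-a)^\beta(b-v)^\beta .
$$
Then $|\langle Z_I,w\rangle|\le\|w\|V_I$. Let $w_\circ$ be the constant equal to the value of $w$ when $u$ and $v$ are the midpoint of $I$. Note that $\|w_\circ\|\le\|w\|$. For a constant $k$ we write $\hat k=k\e^{-s/\gamma}$, so that $\|k\|=4^{-\beta}\hat k$.

Let $\cC$ be the class of $C^1$ functions $w\ge1$ with $\|w\|<\infty$ and
$$
|\partial_u\log w|\le\gamma^{-1}(u-a)^{-1},\qquad|\partial_v\log w|\le\gamma^{-1}(b-v)^{-1}.
$$
Put $\cE_s(w)=\E(1-\e^{-\langle Z_I,w\rangle})$. The class $\cC$ contains $1+tw'$ for every smooth $w'\ge0$ and small $t>0$. By analyticity in $t$, the values of $\cE_s$ on $\cC$ determine the law of $Z_I$. By \eqref{glue} they determine the whole pinning law. By \eqref{E61}, for nonnegative $w,w'$,
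\begin{equation}\label{E62}
|\cE_s(w)-\cE_s(w')|\le Cs^{-2}\|w-w'\|^{z_s}.
\end{equation}

Let $P^1,P^2$ be tame. We measure their distance at scale $s$ by
$$
D_s=\cE^1_s-\cE_s^2,\qquad\cD(s)=s^2\sup_{w\in\cC}\frac{|D_s(w)|}{\|w\|^{z_s}}\le C.
$$
For constant $w$ we use the normalised functions
$$
\rho^i(s,x)=\frac{2\e^{s-x}}{\Gamma(1-\gamma)}\cE^i_s(\e^{x/\gamma}),\qquad d=\rho^1-\rho^2,\qquad\bar\rho=\tfrac12(\rho^1+\rho^2).
$$
For $0\le x\le s$ we have $\rho^i\le Cs^{-2}$ and $|d|\le Cs^{-2}\cD(s)$.

Let $J$ have scale $s-\ell$, where $L=\e^\ell$ is an integer, and let $w\in\cC$ be a function on $J$. Put $\eta=\ell/s$ and $z=z_s$. Cut $J$ into blocks $I_1,\dots,I_L$ of scale $s$. Fix $i$. Place independent measures in the blocks, with law $P^1$ to the left of $I_i$ and law $P^2$ to the right, and glue them by \eqref{glue}. The result is affine in the measure placed in $I_i$:
$$
\langle Z_J,w\rangle=B_i+\langle Z_{I_i},w_i\rangle .
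$$
Here $B_i\ge0$ and $w_i$ depend only on the other blocks, and the map $w\mapsto w_i$ is linear and positive. The function $w_i$ is $w$ plus positive mixtures of functions such as $(u-v')^{-1/\gamma}w(u',v)$, with $u'\le v'$ to the left of $I_i$. Hence $w_i\in\cC$. Exchanging the blocks one at a time, we obtain the identity
\begin{equation}\label{Lind}
D_{s-\ell}(w)=\sum_{i\le L}\E\big[\e^{-B_i}D_s(w_i)\big].
\end{equation}

Expand $w_i$ over sets of visited blocks. The norm of each term is at most $\|w\|$ times \eqref{chain} with the factor $V_i$ left out. Let $\eta$ be below a small constant. By \eqref{sums} and \eqref{E61}, for $r\ge0$,
\begin{equation}\label{E64}
\sum_{\text{terms with $r$ blocks besides $I_i$}}\E\|\text{term}\|^z\le C(C\eta)^r\pi_i\|w\|^z,\qquad\E B_i^z\le C\|w\|^z/s .
\end{equation}
In particular $\sum_i\E\|w_i\|^z\le C\|w\|^z$.

A \emph{grid} is a set of the form $s_0+\mathbb Z\log2$. All constants are independent of the grid.

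\begin{lemma}\label{L61}
If $s\ge s_1$ lies in the grid containing $s_1$, then $\cD(s_1)\le s^C\cD(s)^{1/2}$.
\end{lemma}
\begin{proof}
By \eqref{Lind} and \eqref{E64}, $|D_{s-\ell}(w)|\le\min(1,C\cD(s)s^{-2}\|w\|^{z})$. Use $\min(1,t)\le t^{z_{s-\ell}/z}$. This gives $\cD(s-\ell)\le C\cD(s)^{z_{s-\ell}/z_s}$. Iterate $O(\log s)$ times. The product of the exponents is $z_{s_1}/z_s\ge1/2$.
\end{proof}

\subsection{Reduction to constant functions}
In the rest of this section $s$ is large and $\frac12s^{0.9}\le\ell\le2s^{0.9}$, so that $\eta$ is of order $s^{-0.1}$.

\begin{lemma}\label{L62}
For $w\in\cC$,
\begin{gather}
\sum_i\E\|w_i-w_{i\circ}\|^z\le Cs^{-1}\log s\,\|w\|^z,\label{E65}\\
\sum_i\E|D_s(w_i)-D_s(w_{i\circ})|\le Cs^{-2}\big(\cD(s)s^{-1}\log s+s^{-1.8}\big)\|w\|^z .\label{E66}
\end{gather}
Moreover,
\begin{equation}\label{E67}
\cD(s-\ell)\le Cs^2\sup_{0\le x\le s}|d(s,x)|+C\eta\cD(s)+Cs^{-1.8}.
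\end{equation}
\end{lemma}
\begin{proof}
Let $R=s^4$. The blocks $I_i$ with $\min(i,L+1-i)\le L^{1/3}$ have $\sum\pi_i\le CL^{-1/3}$, so they may be ignored. For any other $i$ write $w_i=w^{\rm far}+w^{\rm near}$, where $w^{\rm far}$ collects the terms that visit no other block within distance $R$ of $I_i$. By the definition of $\cC$, $w^{\rm far}$ varies over $I_i$ by a factor $1+O(1/R)$. Hence
$$
\|w_i-w_{i\circ}\|\le CR^{-1}\|w^{\rm far}\|+2\|w^{\rm near}\| .
$$
Group the terms of $w^{\rm near}$ according to the visited block $I_j$ nearest to $I_i$. By \eqref{chain} and \eqref{sums},
$$
\|w^{\rm near}\|\le\sum_{0<|j-i|\le R}V_jT_j,\qquad\E T_j^z\le C|i-j|^{-z/\gamma}\pi_i\|w\|^z,
$$
where $T_j$ and $w^{\rm far}$ do not depend on the block $I_j$. Together with \eqref{E61} this proves \eqref{E65}.

By \eqref{E62}, $s^2|D_s(w_i)-D_s(w_{i\circ})|$ is at most $C\min(\cD(s)\|w_i\|^z,\|w_i-w_{i\circ}\|^z)$. This in turn is at most a constant times
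$$
R^{-z}\|w^{\rm far}\|^z+\cD(s)\|w^{\rm near}\|^z+\sum_{0<|j-i|\le R}\|w^{\rm far}\|^{0.02z}(V_jT_j)^{0.98z}.
$$
We have already estimated the first two terms. By \eqref{E61}, $\E V_j^{0.98z}\le Cs^{-1.96}$. By independence and H\"older's inequality, the last sum has expectation at most $Cs^{-1.96}R^{0.02}\pi_i\|w\|^z$. This proves \eqref{E66}.

For \eqref{E67} we may assume that $\|w\|^\gamma\le L^{1/2}$, since otherwise the bound $|D_{s-\ell}|\le1$ suffices. By \eqref{Lind} and \eqref{E66}, it remains to bound $\sum_i\E|D_s(w_{i\circ})|$. The part where $\hat w_{i\circ}\le1$ gives the first term of \eqref{E67}. Suppose that $\hat w_{i\circ}>1$. The restriction of $w$ to $I_i$ has norm at most $CL^{-1/(6\gamma)}$, so $\|w_i\|\le2\|w_i-w\|$. By \eqref{E64} with $r\ge1$, this part gives the second term.
\end{proof}

\subsection{The equation in the scale variable}
For a bounded function $g$ and $0\le x\le s$ put
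$$
\Lambda g(x)=\int_{\max(x,s-\ell)}^s\int_x^{s'}\bar\rho(s,s'+x-x')\,g(x')\,\d x'\,\d s' .
$$

\begin{lemma}\label{L63}
Let $H>0$, and let $G\colon[1,\infty)\to[-1,1]$ satisfy
$$
|G(k)|\le H\hat k^z,\qquad|G(k+k')-G(k)|\le H(\log s)^2\,\hat k'^z\qquad(k\ge1,\ k'\ge0).
$$
Put $g(x)=\e^{s-x}G(\e^{x/\gamma})$. If $w$ is the constant $\e^{x/\gamma}$ with $0\le x\le s-\ell/2$, then
$$
\frac{\e^{s-x}}L\sum_i\E G(w_{i\circ})=g(x)+\Lambda g(x)+O\big(Hs^{-0.19}+\e^{-\ell/2}\big).
$$
If $x\le s-\ell$, the same holds with the factor $\e^{-B_i}$ inside the expectation.
\end{lemma}
\begin{proof}
Let $k=\e^{x/\gamma}$, so that $\hat k^z$ is comparable to $\e^{x-s}$. We call a term negligible if it fits into the stated error. Note that $\eta^2(\log s)^2=O(s^{-0.19})$.

\emph{Step 1.} The ratio $w_{i\circ}/k$ is $1$ plus a sum over nonempty sets of blocks other than $I_i$. A single block $I_j$ with $|i-j|=n$ contributes $Y_jn^{-1/\gamma}(1+O(1/n))$, where $Y_j=Y_{I_j}$. The following three parts of the sum have $z$-th moment $O(\eta^2)$, on average over $i$:
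\begin{itemize}
\item the sets of two or more blocks, by \eqref{E64};
\item the remainders $O(Y_jn^{-1-1/\gamma})$, by \eqref{E61};
\item the single blocks with $Y_j^\gamma\le L^2$, because $\E[Y_j^z;\,Y_j^\gamma\le L^2]\le C\ell s^{-2}$.
\end{itemize}
By the H\"older bound on $G$ we may drop these parts. Each event $\{Y_j^\gamma>L^2\}$ has probability $O(L^{-2})$, and these events are independent. So the cases in which two of them occur are negligible. When just one occurs, we may also drop the summand $1$. Thus, up to a negligible error in $L^1$,
\begin{equation}\label{E68}
G(w_{i\circ})=G(k)+\sum_{j\ne i}G\big(kY_j|i-j|^{-1/\gamma}\big)\mathbf 1_{\{Y_j^\gamma>L^2\}} .
\end{equation}

\emph{Step 2.} Let $\nu(\d y)=\e^y\,P^1(\gamma\log Y_{[s]}\in\d y)$. By \eqref{E61}, $\nu([y,y+1])\le Cs^{-2}\e^{K_0y/s}$. After averaging over $i$, a block at distance $n$ to the left appears in \eqref{E68} with weight $1-n/L$. We replace this weight by $1$, and the sum over $n$ by an integral over $n=\e^t$. The error is $O(H(\log s)^2/s)$ after multiplication by $\e^{s-x}$. The blocks on the left thus contribute
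$$
\int_0^\ell\int_{y>2\ell}g(x+y-t)\,\nu(\d y)\,\d t .
$$
We have $|g|\le CH$ and $|g(x')|\le\e^{s-x'}$. By the second bound and \eqref{E61}, the region $y>s-x+2\ell$ contributes $O(\ell\e^{-\ell})$. By the first, a window of length $O(\ell)$ in $0\le y\le2s$ contributes $O(H\eta^2)$. So we may replace the double integral by $\int\bar g\,\d\nu$, where
$$
\bar g(y)=\int_0^\ell g(x+y-t)\mathbf 1_{\{t\le y\le s-x\}}\d t .
$$
The function $\bar g$ has total variation $O(Hs)$.

Put $\varkappa(t)=\e^{-t}(1-\exp(-\e^{t/\gamma}))/\Gamma(1-\gamma)$. This is a probability density with exponential tails, and by the definition of $\rho^1$,
$$
\int\varkappa(y'-y)\,\nu(\d y')=\tfrac12\rho^1(s,s-y).
$$
Hence $\int\bar g\,\d\nu=\frac12\int\bar g(y)\rho^1(s,s-y)\d y+O(H/s)$. Substitute $s'=s-t$ and $x'=x+y-t$, and add the blocks on the right, which give $\rho^2$. The result is $\Lambda g(x)$.

\emph{Step 3.} Let $x\le s-\ell$, so that $\|w\|\le1$. We show that the right side of \eqref{E68}, multiplied by $1-\e^{-B_i}\le\min(1,B_i^z)$, is negligible. For $G(k)$ this follows from $\E B_i^z\le C/s$. We split the $j$-th term according to the value of $(\hat kV_j)^\gamma$.
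\begin{itemize}
\item If it exceeds $L^2$, use $|G|\le1$ and \eqref{E61}. The total is $O(\e^{x-s}/L)$.
\item If it lies in $[L^{-1},L^2]$, use $|G|\le H(\hat kV_j)^z|i-j|^{-z/\gamma}$. By \eqref{E61}, the expectation of $V_j^z$ on this event is $O(\ell s^{-2})$. The total is $O(H\eta^2\hat k^z)$.
\item If it is below $L^{-1}$, then by \eqref{chain} the conditional expectation of $B_i^z$ given the block $I_j$ is at most $C/s+C\pi_j\|w\|^zV_j^z\le C/s$. The total is $O(H\hat k^z/s)$.\qedhere
\end{itemize}
\end{proof}

\begin{proposition}\label{P64}
For $0\le x\le s-\ell$,
\begin{equation}\label{Euler}
d(s-\ell,x)=d(s,x)+\Lambda\big[d(s,\cdot)\big](x)+O\big(s^{-2}(s^{-0.19}\cD(s)+s^{-1.8})\big).
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{Lind} and \eqref{E66}, it is enough to check that Lemma \ref{L63} applies to $G=D_s$ with $H=Cs^{-2}(\cD(s)+s^{-2})$. Only the H\"older bound for $k'\le k$ needs a proof. The function $t\mapsto D_s(k(1+t))$ is analytic in the disc $|t-\frac12|<\frac32$, where it is bounded by $Cs^{-2}\hat k^z$. On $[0,1]$ it is bounded by $CH\hat k^z$. Its Taylor polynomial of degree $C\log s$ approximates it in $C^1([0,1])$ up to $s^{-4}\hat k^z$. By Markov's inequality for derivatives of polynomials, its derivative on $[0,1]$ is at most $CH(\log s)^2\hat k^z$.
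\end{proof}

\section{Proof of Theorem \ref{TP}}\label{SU}
\subsection{Behaviour on small intervals}
Let $\mathcal K=\{(\tau,\xi)\colon\tau>0,\ 0\le\xi\le\tau\}$.

\begin{lemma}\label{L71}
Let $P_j^1,P_j^2$ be tame, with constants independent of $j$. Let $s_j\le t_j$ be points of a grid, which may depend on $j$, with $s_j\to\infty$ and $s_j/t_j\to\tau_0$. Suppose that $\cD_j(s)\le\Delta_j$ at all grid points $s\ge s_j$, where $\Delta_j\ge s_j^{-3/2}$. Consider the functions
$$
t_j^2\,\bar\rho_j(t_j\tau,t_j\xi),\qquad t_j^2\Delta_j^{-1}d_j(t_j\tau,t_j\xi),
$$
where $t_j\tau$ is rounded up to a grid point not less than $s_j$. Along a subsequence they converge locally uniformly on $\mathcal K\cap\{\tau\ge\tau_0\}$. The limits $\bar r$ and $\mathsf d$ are bounded by $C\tau^{-2}$. They are Lipschitz, with derivatives bounded by $C\tau^{-3}$, and
\begin{equation}\label{E71}
\mathsf d(\tau,\xi)=\int_\tau^\infty\int_\xi^{\tau'}\bar r(\tau',\tau'+\xi-\xi')\,\mathsf d(\tau',\xi')\,\d\xi'\,\d\tau' .
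\end{equation}
\end{lemma}
\begin{proof}
Denote the rescaled functions by $\bar r_j$ and $\mathsf d_j$. They are bounded by $C\tau^{-2}$. Any two large grid points can be joined to a common, slightly larger one by steps of size comparable to $s^{0.9}$, as allowed in Proposition \ref{P64}. Apply \eqref{Euler} to the given pair and to the pairs $(P_j^i,0)$. It shows that $\mathsf d_j$ and $\bar r_j$ are Lipschitz in $\tau$ with constant $C\tau^{-3}$, up to an error $o(\tau^{-2})$. The error in \eqref{Euler} is $o(\eta s^{-2}\Delta_j)$. Summing \eqref{Euler} from $t_j\tau$ to infinity, we therefore get
$$
\mathsf d_j(\tau,\xi)=\int_\tau^\infty Q_j(\tau',\tau'+\xi)\d\tau'+o(1),\qquad Q_j(\tau,\zeta)=\int_{\zeta-\tau}^\tau\bar r_j(\tau,\zeta-\xi')\mathsf d_j(\tau,\xi')\d\xi' .
$$
The function $Q_j$ is bounded by $C\tau^{-3}$. It is Lipschitz in $\tau$ with constant $C\tau^{-4}$, up to an error $o(\tau^{-3})$. A change of variables gives
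$$
\mathsf d_j(\tau,\xi+\kappa)=\int_{\tau+\kappa}^\infty Q_j(\tau'-\kappa,\tau'+\xi)\d\tau'+o(1).
$$
Hence $|\mathsf d_j(\tau,\xi+\kappa)-\mathsf d_j(\tau,\xi)|\le C\kappa\tau^{-3}+o(1)$. The same argument for the pairs $(P_j^i,0)$ handles $\bar r_j$. The Arzel\`a--Ascoli theorem completes the proof.
\end{proof}

In the coordinates $\tau$ and $y=\tau-\xi$, equation \eqref{E71} reads $\mathrm D\mathsf d=\bar r*\mathsf d$. Here $\mathrm D=-\partial_\tau-\partial_y$, and $*$ is convolution on $[0,y]$. In these coordinates put
$$
\rho_*=4\tau^{-2}\e^{2y/\tau},\qquad d_*=\tau^{-3}(1+y/\tau)\e^{2y/\tau}.
$$
We also regard them as functions of $(s,x)$, with $\tau=s$ and $y=s-x$. They satisfy $\mathrm D\rho_*=\frac12\rho_**\rho_*$ and $\mathrm Dd_*=\rho_**d_*$.

\begin{proposition}\label{P72}
For every limit law with parameter $1$ we have $\rho(s,x)/\rho_*(s,x)\to1$ as $s\to\infty$, uniformly in $0\le x\le s$.
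\end{proposition}
\begin{proof}
Take any $t_j\to\infty$, and apply Lemma \ref{L71} with $P^2=0$, $\Delta_j=C$ and $\tau_0=0$. We obtain a limit $f(\tau,y)$ of the rescaled $\rho$, defined for $0\le y\le\tau$. It satisfies $\mathrm Df=\frac12f*f$ and $|\partial_yf|\le C\tau^{-3}$. By \eqref{up} and \eqref{low}, $c\le\tau^2f\le C$.

Put $a(\tau)=\frac12\int_\tau^\infty f(\tau',0)\d\tau'$ and $\psi=\partial_yf-af$. Since $\partial_y(f*f)=f(\tau,0)f+f*\partial_yf$, we find that
$$
\mathrm D\psi=\tfrac12f*\psi .
$$
The function $f$ is a positive solution of the same linear equation, whose kernel is positive. For every $\tau_1$ we have $|\psi|\le Cf/\tau_1$ at $\tau=\tau_1$. By Gronwall's lemma, this inequality persists for all $\tau\le\tau_1$. Letting $\tau_1\to\infty$ gives $\psi=0$.

Thus $f=f(\tau,0)\e^{ay}$. The equation at $y=0$ shows that $f(\tau,0)-a^2$ is constant, and this constant is $0$. So $-2a'=a^2$, and $a=2/(\tau+\text{const})$. The two-sided bound on $f$, as $\tau\to0$, forces the constant to vanish. Hence $f=\rho_*$.
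\end{proof}

\begin{lemma}\label{L73}
If $\bar r=\rho_*$ in Lemma \ref{L71}, then $\mathsf d$ is a constant multiple of $d_*$.
\end{lemma}
\begin{proof}
The function $g=\e^{-2y/\tau}\mathsf d$ satisfies
\begin{equation}\label{E72}
\mathrm Dg=\frac{2(\tau-y)}{\tau^2}\,g+\frac4{\tau^2}\int_0^yg .
\end{equation}
Differentiate twice in $y$, in the sense of distributions. The terms with $\partial_yg$ cancel, and $\mathrm D\partial_y^2g=2\xi\tau^{-2}\partial_y^2g$. So $\e^{-2\xi/\tau}\partial_y^2g$, viewed as a distribution in $\xi$, does not depend on $\tau$. It tends to $0$ as $\tau\to\infty$. Hence $g=a(\tau)+b(\tau)y$.

Now \eqref{E72} becomes $-a'=b+2a/\tau$ and $-b'=2b/\tau+2a/\tau^2$. The solutions $(a,b)$ are spanned by $(\tau^{-3},\tau^{-4})$ and $(1,-2/\tau)$. The bound $|a|\le C\tau^{-2}$ excludes the second one.
\end{proof}

\subsection{Uniqueness}
Let $P^1,P^2$ be limit laws with parameter $1$. They may come from different models with the same $\gamma$. We use the grid containing $s_1$. By Proposition \ref{P72}, the function $\rho$ of $(P^2)^{(a)}$ satisfies, uniformly in $a\ge0$ and $0\le y\le s$,
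\begin{equation}\label{E73}
\rho(s,s-y)=(4+o(1))(s+a)^{-2}\e^{2y/(s+a)},\qquad s\to\infty .
\end{equation}
We show first that, after a dilation, the two laws are at distance $O(s^{-3/2})$ at scale $s$. Then we show that this distance grows at most like a power $1.1$ of the ratio of scales.

\begin{proposition}\label{P74}
After possibly exchanging $P^1$ and $P^2$, there are grid points $s_j\to\infty$ and numbers $a_j\ge0$ such that the pair $(P^1,(P^2)^{(a_j)})$ satisfies $\cD_j(s_j)\le s_j^{-3/2}$.
\end{proposition}
\begin{proof}
We may assume that $\rho^2(s_j,s_j/2)\ge\rho^1(s_j,s_j/2)$ along some sequence. The left side is continuous under dilations. By \eqref{E73} there are $a_j\ge0$ with $a_j=o(s_j)$ such that $d_j(s_j,s_j/2)=0$.

Let $\Delta_j$ be the supremum of $\cD_j(s)$ over the grid points $s\ge s_j$. Suppose that $\Delta_j>s_j^{-3/2}$ along a subsequence. Choose $t_j\ge s_j$ with $\cD_j(t_j)\ge\Delta_j/2$. Passing to a further subsequence, we may apply Lemma \ref{L71}. By \eqref{E73}, $\bar r=\rho_*$, so $\mathsf d=kd_*$ for some constant $k$.

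If $\tau_0>0$, then $\mathsf d$ vanishes at $(\tau_0,\tau_0/2)$, and so $k=0$. If $\tau_0=0$, the bound $|\mathsf d|\le C\tau^{-2}$ as $\tau\to0$ gives $k=0$. In both cases \eqref{E67}, with $s=t_j+\ell$, gives $\cD_j(t_j)=o(\Delta_j)$. This contradicts the choice of $t_j$.
\end{proof}

\begin{proposition}\label{P75}
For all large grid points $s'$ and $s\ge2s'$, and all $a\ge0$, the pair $(P^1,(P^2)^{(a)})$ satisfies
$$
\cD(s')\le C(s/s')^{1.1}\cD(s)+\e^{-\sqrt{s'}} .
$$
\end{proposition}
\begin{proof}
Put $g_s(x)=d_*(s,x)$ for $0\le x\le s$, and $g_s(x)=s^{-3}\min(1,\e^{K_0(2-x/s)})$ for $x\ge s$. For $w\in\cC$ with $w_\circ=\e^{x/\gamma}$ put
$$
\psi_s(w)=\e^{x-s}g_s(x)+As^{-3}\|w-w_\circ\|^{z_s},
$$
where the constant $A$ is chosen below. This is comparable to $s^{-3}\|w\|^{z_s}$. So $\cG(s)=\sup_{w\in\cC}|D_s(w)|/\psi_s(w)$ is comparable to $s\cD(s)$. We claim that, for $\ell$ as in Proposition \ref{P64},
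\begin{equation}\label{E74}
\cG(s-\ell)\le(1+o(\eta))\cG(s)+\e^{-\ell/6}.
\end{equation}
The proposition follows by iteration.

Let $w\in\cC$ be a function at scale $s-\ell$. If $\|w\|^\gamma\ge\e^{\ell/4}$, the bound $|D_{s-\ell}|\le1$ suffices. Otherwise $w_\circ=\e^{x/\gamma}$ with $x\le s-\ell/2$. Define $G$ by
$$
G(\e^{x'/\gamma})=\min\big(1,\cG(s)\e^{x'-s}g_s(x')\big).
$$
This function is nondecreasing. It satisfies the hypotheses of Lemma \ref{L63} with $H=C\cG(s)s^{-3}$, even without the factor $(\log s)^2$. By \eqref{Lind} and \eqref{E65},
$$
|D_{s-\ell}(w)|\le\sum_i\E G(w_{i\circ})+o(\eta)\cG(s)\psi_{s-\ell}(w).
$$
Now $w\le w_\circ+|w-w_\circ|$, and the map $w\mapsto w_{i\circ}$ is linear and positive. By \eqref{E64},
$$
\sum_i\E G(w_{i\circ})\le\sum_i\E G\big((w_\circ)_{i\circ}\big)+C_4\cG(s)s^{-3}\|w-w_\circ\|^{z_s},
$$
where $C_4$ does not depend on $A$. We take $A=2C_4$. Since $\|w-w_\circ\|\le\e^\ell$, the last term is at most $\cG(s)$ times the second part of $\psi_{s-\ell}(w)$.

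By Lemma \ref{L63}, the sum on the right is at most
$$
\e^{x-s+\ell}\Big[\cG(s)\big(g_s(x)+\Lambda g_s(x)+o(\eta s^{-3})\big)+C\e^{-\ell/2}\Big].
$$
It remains to check that $g_s(x)+\Lambda g_s(x)\le(1+o(\eta))g_{s-\ell}(x)$. For $x\le s-\ell$ this holds because $\mathrm Dd_*=\rho_**d_*$ and, by \eqref{E73}, $\bar\rho\le(1+o(1))\rho_*$. For $s-\ell\le x\le s-\ell/2$, the left side is at most $s^{-3}(1+3\eta+C\eta^2)$, while $g_{s-\ell}(x)=(s-\ell)^{-3}$. This proves \eqref{E74}.
\end{proof}

We can now show that $P^1=P^2$. By Propositions \ref{P74} and \ref{P75}, $\limsup_j\cD_j(s')\le\e^{-\sqrt{s'}}$ for every large grid point $s'$. Lemma \ref{L61} then gives $\cD_j(s_1)\to0$. If $a_j\to\infty$ along a subsequence, then by \eqref{up} the laws $(P^2)^{(a_j)}$ tend to the zero measure. This is impossible, by \eqref{low} for $P^1$. So $a_j\to a<\infty$ along a subsequence, and $P^1=(P^2)^{(a)}$. The growth rate in Proposition \ref{P51} shows that $a=0$.

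Thus there is exactly one limit law $\mathbf P_1$ with parameter $1$. By dilation there is exactly one limit law $\mathbf P_\lambda$ with parameter $\lambda$, and $Z^\ve$ converges to it. Formula \eqref{UV} is Proposition \ref{P72} with $x=0$.

\subsection{Independence of the noise}
By dilation we may take $\lambda=1$. Let $(Z,W)$ be a limit point of $(Z^\ve,W^\ve)$, and write $W(I)$ for the increment of $W$ over $I$. The pairs $(Z_I,W(I))$ are stationary, and independent for disjoint intervals. Fix $b\in[-1,1]$. Change the law of $Z_I$ by the density
$$
M_I=\exp\big(bW(I)-b^2\sigma^2|I|/2\big).
$$
These laws are consistent and define a pinning law $\tilde P$.

If $I$ has scale $s$, then $\|M_I-1\|_{L^s(\Omega)}\le C\sqrt s\,\e^{-s/2}$. Apply H\"older's inequality with exponents $s$ and $s/(s-1)$. It shows that $\tilde P$ is tame, with $K_0+2$ in place of $K_0$. With this constant it also gives $\cD(s)\le C\e^{-s/3}$ for the pair $(\mathbf P_1,\tilde P)$. By Lemma \ref{L61}, $\tilde P=\mathbf P_1$.

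Since $b$ is arbitrary, $Z_I$ is independent of $W(I)$ for every $I$. Hence, for any partition $(I_k)$ of an interval $J$, the family $(Z_{I_k})$ is independent of the family $(W(I_k))$. By \eqref{glue}, $Z_J$ is a function of the first family. So $Z$ is independent of $W$, and (i) is proved.

\subsection{The degenerate cases}
Under $\mathbf P_1$, $Y_{[s]}\to0$ in probability as $s\to\infty$, by \eqref{up}. Also $Y_{[s]}\to\infty$ in probability as $s\to-\infty$. To see this, apply the law of large numbers in \eqref{E36} to blocks so long that $\E\log^+Y_{I_j}>C$. By dilation, $Z(I^2)$ under $\mathbf P_{\lambda'}$ tends to $0$ as $\lambda'\to0$, and to $\infty$ as $\lambda'\to\infty$. Now compare $h_\ve$ with a number $h'_\ve$ such that $F(h_\ve')=\lambda'\ve$, and use monotonicity in $h$. This proves (ii) and completes the proof of Theorem \ref{TP}. \qed

\section{Proof of Theorem \ref{TB}}\label{SB}
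We use the notation of Appendix \ref{App}. Let $\tilde Z^\ve$ be the image of $c_K\ve^{3/2}\mathcal Z$ under multiplication by $\ve$. It differs from $Z^\ve$ by displacements of size at most $\ve$. After rescaling, \eqref{EA1} becomes
\begin{equation}\label{E81}
\phi^\ve(t,x)=\phi^{M,\ve}(t,x)+2\sqrt{2\pi}\int_{0<u\le v<t}b^\ve(u)\,\tilde Z^\ve(\d u,\d v)\,q^\ve_{t-v}(x),
\end{equation}
where
$$
q^\ve_t(x)=\int_0^\infty M\e^{-My}q_t(x+\sqrt\ve y)\d y,\qquad b^\ve(u)=\int_0^\infty q_u^\ve(y)\phi_0(y)\d y .
$$
Here $\phi^{M,\ve}$ solves the heat equation with the Robin condition $\partial_x\phi=\ve^{-1/2}M\phi$ and initial value $\phi_0$. It converges to the Dirichlet solution $\phi^D$, together with its derivatives, locally uniformly on $(0,\infty)^2$. Likewise $q^\ve\to q$ with its derivatives, uniformly for $x$ bounded away from $0$. Finally $b^\ve\to b=\int q_\cdot(y)\phi_0(y)\d y$ locally uniformly on $(0,\infty)$, and $b^\ve(u)\le C_T(u+\ve)^{-1/2}$ for $u\le T$.

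By \eqref{wt}, the contribution of small $u$ in \eqref{E81} is uniformly small in probability. For $\lambda=0$ we use here monotonicity in $h$. Hence $\phi^\ve$ and $\partial_x\phi^\ve$ converge as Theorem \ref{TP} dictates, with the limit \eqref{E24}. Since $\phi\ge\phi^D>0$, the convergence in (i) and (ii) follows. The function $\phi$ solves the heat equation on $(0,\infty)^2$, so $X^Z$ solves the Burgers equation there.

We have
$$
\int_0^\infty q_a(x)q_{a'}(x)\d x=\frac{(a+a')^{-3/2}}{2\sqrt{2\pi}},\qquad\int_0^\infty p_a^D(y,x)q_{a'}(x)\d x=q_{a+a'}(y).
$$
Together with \eqref{glue}, these identities give $\phi(t,x)=\int\phi(r,y)p_{r,t}(y,x)\d y$ almost surely for $r<t$. The kernel $p_{r,t}$ is independent of the past before $r$, and its law depends only on $t-r$. Since $X^Z(r,\cdot)$ determines $\phi(r,\cdot)$ up to a constant factor, $X^Z$ is a time-homogeneous Markov process.

The field $X=X^Z$ determines $\phi$, because $\partial_t\log\phi=\frac12(X^2-\partial_xX)$ and $\phi(0,\cdot)=\phi_0$. The variable $\phi(1,1)\ge cZ([0,\frac12]^2)$ is finite, and by \eqref{low} it has infinite mean. So $X$ is not deterministic. This proves (i) and (ii).

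For (iii), let $m(\d r)=\phi^\ve(r,0)\d r$, so that $\phi^\ve(t,x)=\phi^D(t,x)+\int_0^tq_{t-r}(x)m(\d r)$. Fix $t,x>0$ and a small $\kappa>0$, and let $I=(t-2\kappa,t-\kappa)$. In the expansion \eqref{EA1} for the boundary value, keep only the terms with no point in $(t-3\kappa,t-2\kappa)$. This gives
$$
m(I)\ge c\,\tilde Z^\ve(I^2)\big(1+m([0,t-3\kappa])\big).
$$
By Theorem \ref{TP}(ii), $\tilde Z^\ve(I^2)\to\infty$ in probability. Hence the integral over $[t-3\kappa,t]$ makes up a fraction of $\phi^\ve(t,x)$ which tends to $1$, and $\phi^\ve(t,x)\to\infty$. Since $-\partial_x\log q_r(x)=x/r-1/x$, we get $X^\ve(t,x)\ge x/(4\kappa)-1/x$ with probability tending to $1$. Let $\kappa\to0$. \qed

\appendix
\section{Proof of Lemma \ref{LA}}\label{App}
Let $\ve=1$. Let $h$ range over a compact interval containing $[-\|\omega\|_\infty-2,\|\omega\|_\infty+2]$ and all the $h_\ve$. Choose $M$ so large that $\zeta(t):=M+h+\omega_{\lceil t\rceil}\ge1$. The boundary condition in \eqref{E21} reads $\partial_x\phi-M\phi=-\zeta\phi$.

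Let $\phi^M$ be the solution with $\zeta=0$, and put
$$
K(t,x)=\int_0^\infty\e^{-My}q_t(x+y)\d y,\qquad K(t)=K(t,0).
$$
The Laplace transform of $K(t,x)$ in $t$ is $\e^{-x\sqrt{2\lambda}}/(M+\sqrt{2\lambda})$. Therefore
$$
\phi(t,x)=\phi^M(t,x)+\int_0^tK(t-r,x)\zeta(r)\phi(r,0)\d r,\qquad\phi^M(t,0)=2\int_0^\infty K(t,y)\phi_0(y)\d y .
$$
The function $K(t)$ is comparable to $\min(t^{-1/2},t^{-3/2})$, and $K(t)\sim c_Kt^{-3/2}$ as $t\to\infty$, where $c_K=M^{-2}(2\pi)^{-1/2}$. Iterating the equation, we obtain
\begin{equation}\label{EA1}
\phi(t,x)=\phi^M(t,x)+\int_{0<u\le v<t}\phi^M(u,0)\,\mathcal Z(\d u,\d v)\,K(t-v,x),
\end{equation}
where
$$
\mathcal Z=\sum_{r\ge1}\int_{t_1<\dots<t_r}\delta_{(t_1,t_r)}\prod_{i\le r}\zeta(t_i)\prod_{i<r}K(t_{i+1}-t_i)\,\d t_1\cdots\d t_r .
$$
We define $Z_{a,b}=c_K\mathcal Z((a-1,a]\times(b-1,b])$. Continuity and monotonicity are clear.

To prove \eqref{cut}, split a configuration $(t_1,\dots,t_r)$ at its last point $v\le m$ and the next point $u>m$. Let $v\in(i-1,i]$ and $u\in(j-1,j]$. If $j-i\ge2$, then $K(u-v)/c_K$ is comparable to $(j-i)^{-3/2}$, and the ratio tends to $1$ as $j-i\to\infty$. If $j=i+1$, the lower bound holds because $K\ge c$ on $(0,2]$.

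For the upper bound when $j=i+1$, let $f(v)$ be the density of the last point of the left part. On $(i-1,i]$ it solves
$$
f(v)=\zeta(v)\Big(f_0(v)+\int_{i-1}^vK(v-r)f(r)\d r\Big).
$$
Here $f_0=1$ if $i=a$. Otherwise $f_0$ is a positive mixture of the functions $K(v-r)$ with $r\le i-1$. In both cases $cf_0(i)\le f_0(v)\le C(v-i+1)^{-1/2}f_0(i)$. Hence
$$
f(v)\le C(v-i+1)^{-1/2}\int_{i-1}^if .
$$
The symmetric bound holds for the first point of the right part. The function $(v-i+1)^{-1/2}(u-v)^{-1/2}(i+1-u)^{-1/2}$ is integrable over $(i-1,i]\times(i,i+1]$. This proves Hypothesis \ref{H}(i).

Raising $\omega_m$ by $t$ multiplies the weight of every configuration that visits $(m-1,m]$ by at least $1+ct$. The total weight of these configurations is at least $cZ_{a,m-1}Z_{m+1,b}$. This proves (ii).

Finally let $X_0=0$. Then $c(1+u)^{-1/2}\le\phi^M(u,0)\le1$. So $\int_0^N\phi(r,0)\d r$ and $Y_N$ agree up to factors polynomial in $N$, which gives the formula for $F$. If $h\le-\|\omega\|_\infty$, then $\phi\le1$ by the maximum principle, so $F=0$. If $h\ge\|\omega\|_\infty+1$, then $\e^{t/2-x}$ is a subsolution, so $F\ge1/2$. This proves (iii). \qed

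\begin{thebibliography}{99}
\bibitem{ABL} A. Agresti, A. Blessing and E. Luongo, {\em Global well-posedness of 2D Navier--Stokes with Dirichlet boundary fractional noise}, arXiv:2407.03988.
\bibitem{AB} E. Al\`os and S. Bonaccorsi, {\em Stochastic partial differential equations with Dirichlet white-noise boundary conditions}, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 38} (2002), 125--154.
\bibitem{BGPR} Z. Brze\'zniak, B. Goldys, S. Peszat and F. Russo, {\em Second order PDEs with Dirichlet white noise boundary conditions}, J. Evol. Equ. {\bf 15} (2015), 1--26.
\bibitem{CaD} F. Caravenna and A. Donadini, {\em Enhanced noise sensitivity, 2D directed polymers and Stochastic Heat Flow}, arXiv preprint, 2025.
\bibitem{CSZ1} F. Caravenna, R. Sun and N. Zygouras, {\em The continuum disordered pinning model}, Probab. Theory Related Fields {\bf 164} (2016).
\bibitem{CSZ2} F. Caravenna, R. Sun and N. Zygouras, {\em Universality in marginally relevant disordered systems}, Ann. Appl. Probab. {\bf 27} (2017).
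\bibitem{CSZ3} F. Caravenna, R. Sun and N. Zygouras, {\em The critical 2d Stochastic Heat Flow}, Invent. Math. {\bf 233} (2023).
\bibitem{CD} X. Chen, V. Dagard, B. Derrida, Y. Hu, M. Lifshits and Z. Shi, {\em The Derrida--Retaux conjecture on recursive models}, Ann. Probab. {\bf 49} (2021).
\bibitem{DZ} G. Da Prato and J. Zabczyk, {\em Evolution equations with white-noise boundary conditions}, Stochastics Stochastics Rep. {\bf 42} (1993), 167--182.
\bibitem{DGLT} B. Derrida, G. Giacomin, H. Lacoin and F. L. Toninelli, {\em Fractional moment bounds and disorder relevance for pinning models}, Comm. Math. Phys. {\bf 287} (2009).
\bibitem{DR} B. Derrida and M. Retaux, {\em The depinning transition in presence of disorder: a toy model}, J. Stat. Phys. {\bf 156} (2014).
\bibitem{GLT} G. Giacomin, H. Lacoin and F. L. Toninelli, {\em Marginal relevance of disorder for pinning models}, Comm. Pure Appl. Math. {\bf 63} (2010).
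\bibitem{GT} G. Giacomin and F. L. Toninelli, {\em Smoothing effect of quenched disorder on polymer depinning transitions}, Comm. Math. Phys. {\bf 266} (2006).
\bibitem{GP} B. Goldys and S. Peszat, {\em Linear parabolic equation with Dirichlet white noise boundary conditions}, arXiv preprint, 2021.
\bibitem{Go} G. Gomez, {\em Disordered systems and (subcritical) polynomial chaos with heavy-tail disorder}, arXiv:2602.04429.
\bibitem{GuT} Y. Gu and L.-C. Tsai, {\em Stochastic heat flow is a black noise}, arXiv preprint, 2025.
\bibitem{HMP} Y. Hu, B. Mallein and M. Pain, {\em An exactly solvable continuous-time Derrida--Retaux model}, Comm. Math. Phys. {\bf 375} (2020).
\bibitem{JL} S. Junk and H. Lacoin, {\em The tail distribution of the partition function for directed polymers in the weak disorder phase}, Comm. Math. Phys. (2025).
\bibitem{La} H. Lacoin, {\em The localization transition for the directed polymer in a random environment is smooth}, arXiv:2505.13382.
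\bibitem{Ts} L.-C. Tsai, {\em Stochastic heat flow by moments}, arXiv preprint, 2024.
\bibitem{WY} R. Wei and J. Yu, {\em The critical disordered pinning measure}, arXiv preprint, 2024.
\end{thebibliography}
\end{document}
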